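\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\pr}{{\rm Pr}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\Tdim}{Tdim}
\DeclareMathOperator{\VC}{VC}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1.}}{\hfill$\blacksquare$\par\vspace{0.2cm}}

\begin{document}

\title{Orderable colorings and a polynomial bound\\ in Hodges' theorem on trees and ladders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\it threshold dimension} of a class of Boolean functions is the length of its longest ladder, or half graph, and its {\it Littlestone dimension} is the largest depth of a binary tree that it shatters.
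Shelah showed that these two parameters are finite simultaneously, and Hodges [{\it Mathematika}, 28 (1981), 67--71] proved that threshold dimension $k$ forces Littlestone dimension $O(2^k)$.
We show that the exponential loss is unnecessary: the Littlestone dimension is $O(k^2\log k)$.
More precisely, it is $O(Vk\log k)$ for classes of VC-dimension $V$, which is best possible up to the logarithmic factor when $V$ is fixed.
It follows that the dual of a class of Littlestone dimension $d$ has Littlestone dimension $2^{O(d)}$, in place of the usual doubly exponential bound.
For graphs without a half graph of length $k$, we obtain polynomial dependence on $k$ in the exponents of the stable regularity lemma and of the Erd\H{o}s-Hajnal property.
The proof finds an orderable complete bipartite graph by averaging over random orderings of almost color-homogeneous sets.
\end{abstract}

\section{Introduction}
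\label{sec:introduction}

Many Ramsey-type theorems extract a linearly ordered configuration from a branching one.
This paper concerns the quantitative form of one such theorem, which is basic to both stability theory and online learning.
By a {\it class} on a set $X$ we mean a set $\cH$ of functions from $X$ to $\{0,1\}$.
We write $\log$ for the logarithm to base $2$.

\begin{definition}\label{def:ladder}
{\rm
A {\it ladder of length $k$} in $\cH$ consists of points $x_1,\ldots,x_k\in X$ and functions $h_0,h_1,\ldots,h_k\in\cH$ such that $h_j(x_i)=1$ if and only if $i\leq j$.
The {\it threshold dimension} $\Tdim(\cH)$ is the supremum of the lengths of the ladders in $\cH$.
}
\end{definition}

Many authors omit $h_0$; this changes the parameter by at most one.

\begin{definition}\label{def:tree}
{\rm
The class $\cH$ {\it shatters a tree of depth $d$} if there are points $x_u\in X$, indexed by the binary strings $u$ of length less than $d$, and functions $h_y\in\cH$, indexed by $y\in\{0,1\}^d$, such that $h_y(x_u)=i$ whenever $i\in\{0,1\}$ and the string $ui$ is a prefix of $y$.
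The {\it Littlestone dimension} $\Ldim(\cH)$ is the supremum of all such $d$.
}
\end{definition}

Littlestone~\cite{Lit} showed that $\Ldim(\cH)$ is the optimal number of mistakes in learning $\cH$ online.
In model theory the same parameter is Shelah's $2$-rank (see~\cite{ChFr}), and a part of the Unstable Formula Theorem~\cite{She} says that $\Ldim(\cH)$ is finite if and only if $\Tdim(\cH)$ is finite.
In 1981, Hodges~\cite{Hod} (see also \cite[Lemma~6.7.9]{HodBook}) gave a finite proof, which bounds each parameter by an exponential function of the other.
His theorem is an ingredient of the stable regularity lemma of Malliaris and Shelah~\cite{MaSh}, and of the result of Alon, Livni, Malliaris and Moran~\cite{ALMM} that privately learnable classes have finite Littlestone dimension.
A recent account of this circle of ideas is given in~\cite{MaMo}.

In one direction the exponential is needed, since a ladder of length $2^d-1$, viewed as a class, has Littlestone dimension $d$.
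For the other direction, let $L(k)$ be the maximum of $\Ldim(\cH)$ over all classes with $\Tdim(\cH)\leq k$.
Hodges' theorem gives $L(k)=O(2^k)$, while simple examples give $L(k)\geq k$.
As far as we know, no subexponential upper bound has been obtained, and it has remained open whether $L(k)$ grows exponentially.
Our first result shows that the growth is polynomial.

\begin{theorem}\label{thm:poly}
For any integer $k\geq 1$, we have
$$k\leq L(k)\leq 150k^2\log(2k).$$
\end{theorem}

The {\it VC-dimension} $\VC(\cH)$ is the supremum of the sizes of the finite sets $S\subseteq X$ on which $\cH$ realizes all $2^{|S|}$ functions.
It never exceeds $\Tdim(\cH)$, so the upper bound above is a special case of our second result.

\begin{theorem}\label{thm:VC}
Let $k\geq V\geq 1$ be integers.
If $\Tdim(\cH)\leq k$ and $\VC(\cH)\leq V$, then
$$\Ldim(\cH)\leq 150Vk\log(2k).$$
\end{theorem}

For fixed $V$, this is tight up to a factor $O(\log k)$; see Proposition~\ref{prop:lower}.

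We give two applications.
The {\it dual} of $\cH$ is the class $\cH^*$ on the set $\cH$ formed by the maps $h\mapsto h(x)$ with $x\in X$.
Passing through ladders yields the doubly exponential estimate $\Ldim(\cH^*)\leq 2^{2^{d+2}}-2$, where $d=\Ldim(\cH)$; see~\cite{Bha,BLM}.
We show that a single exponential is the truth.

\begin{corollary}\label{cor:dual}
For any integer $d\geq 0$, we have
$$2^{d+1}-1\leq \max\left\{\Ldim(\cH^*)\colon\, \Ldim(\cH)\leq d\right\}\leq 600(d+2)4^d.$$
\end{corollary}

A graph $G$ is {\it $k$-stable} if there are no vertices $a_1,\ldots,a_k,b_1,\ldots,b_k$ such that $a_ib_j\in E(G)$ if and only if $i\leq j$.
Malliaris and Shelah~\cite{MaSh} proved that such graphs have regular partitions with no exceptional pairs and $(1/\varepsilon)^{2^{O(k)}}$ parts, and that they contain a clique or an independent set of size $\Omega(|V(G)|^{c})$ with $c=2^{-O(k)}$; see also~\cite{ChSt,MaTe}.
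Their arguments depend on $k$ through the Littlestone dimension, so Theorem~\ref{thm:poly} improves both exponents.
The {\it density} of a pair $(A,B)$ of vertex sets is the proportion of pairs in $A\times B$ that are edges.

\begin{corollary}\label{cor:stable}
Let $G$ be a $k$-stable graph on $n$ vertices, and let $d=\lfloor 150k^2\log(2k)\rfloor$.
\begin{itemize}
\item[{\rm (i)}] For any $0<\varepsilon<\frac12$, there is a partition of $V(G)$ into at most $(12/\varepsilon)^{d+1}$ parts such that every pair of parts, distinct or not, has density at most $\varepsilon$ or at least $1-\varepsilon$.
\item[{\rm (ii)}] $G$ has an induced threshold subgraph\footnote{A graph is a {\it threshold graph} if its vertices can be ordered so that each one is adjacent to all or to none of the later ones.} on at least $n^{1/(d+1)}$ vertices, and hence a clique or an independent set of size at least $\frac12 n^{1/(d+1)}$.
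\end{itemize}
\end{corollary}

Our problem is related to the recent work of Li~\cite{Li} on the orderable colorings of Richer~\cite{Ric}, in which the color of an edge depends only on its earlier endpoint in some ordering of the vertices.
Building on a theorem of Ryser~\cite{Rys}, Li~\cite[Lemma~4.1]{Li} showed that a $2$-edge-colored $K_{s,t}$ is orderable exactly when the rows of its color matrix can be permuted so that all columns lie in
$$\mathcal{C}_s=\left\{1^j0^{s-j}\colon\, 0\leq j\leq s\right\}.$$
Large orderable subgraphs are then found in \cite[Section~4]{Li} by averaging, over all ordered tuples on one side, the number of compatible vertices on the other side.
For Gallai-colorings, this average is taken in a weighted reduced graph whose vertices are color-homogeneous sets.

A ladder of length $s$ is an orderable $K_{s,s+1}$ in which every member of $\mathcal{C}_s$ occurs, and our proof resembles Li's averaging argument, with two differences.
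First, no Gallai partition is available.
We use a hierarchy of almost color-homogeneous sets obtained from Haussler's packing lemma, a device familiar from regularity lemmas for bounded VC-dimension~\cite{FoPS,LoSz}.
Second, a uniformly random tuple may have very few compatible vertices.
We generate the tuple and its ordering by a branching process instead.
Each branching halves the chance that a given vertex remains compatible, which is the loss that makes Hodges' bound exponential.
Here, however, the process continues on both sides of the branching, and the two effects cancel exactly.

Section~\ref{sec:pre} collects the facts that we need about the three dimensions.
Theorems~\ref{thm:poly} and \ref{thm:VC} are proved in Section~\ref{sec:ladders}, and Corollaries~\ref{cor:dual} and \ref{cor:stable} in Section~\ref{sec:appl}.
Section~\ref{sec:conclu} discusses what remains open.

\section{Preliminaries}
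\label{sec:pre}

For $x\in X$ and $i\in\{0,1\}$, let $\cH_{x,i}=\{h\in\cH\colon\, h(x)=i\}$.
We put $\Ldim(\emptyset)=-1$, and write $\mathbf{1}_A$ for the indicator of a statement $A$.
The following facts are standard.

\begin{fact}\label{fa:basic}
Let $\cH$ be a nonempty class on $X$.
\begin{itemize}
\item[{\rm (i)}] $\VC(\cH)\leq\Tdim(\cH)$.
\item[{\rm (ii)}] $\Tdim(\cH^*)\leq \Tdim(\cH)+1$.
\item[{\rm (iii)}] If $\Ldim(\cH)\leq d$, then $\Tdim(\cH)\leq 2^{d+1}-2$.
\item[{\rm (iv)}] If $\Ldim(\cH)\leq d$ and $x\in X$, then $\Ldim(\cH_{x,i})\leq d-1$ for some $i\in\{0,1\}$.
\end{itemize}
\end{fact}

\begin{pf}
(i) If all vectors of $\{0,1\}^s$ occur on some $s$ points, then so do those of $\mathcal{C}_s$.

(ii) A ladder of length $m$ in $\cH^*$ gives $g_1,\ldots,g_m\in\cH$ and $x_0,\ldots,x_m\in X$ with $g_i(x_j)=1$ if and only if $i\leq j$.
The points $x_{m-1},\ldots,x_1$ and the functions $g_m,\ldots,g_1$, in these orders, form a ladder of length $m-1$ in $\cH$.

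(iii) By binary search, the $2^{d+1}$ functions of a ladder of length $2^{d+1}-1$ shatter a tree of depth $d+1$.

(iv) Otherwise, two trees of depth $d$ placed below the root $x$ form a shattered tree of depth $d+1$.
\end{pf}

The only external result needed in our proofs is Haussler's packing lemma.

\begin{lemma}{\normalfont (\cite{Hau})}\label{le:packing}
Let $\cH$ be a class on a finite set $X$ with $\VC(\cH)\leq V$, let $P$ be a probability measure on $X$, and let $0<\varepsilon\leq 1$.
If any two distinct members of $\cH$ differ on a set of measure at least $\varepsilon$, then $|\cH|\leq e(V+1)(2e/\varepsilon)^V$.
\end{lemma}

We also record the familiar example behind the lower bound in Theorem~\ref{thm:poly}.

\begin{proposition}\label{prop:lower}
For any $k\geq 1$, there is a class $\cH$ with $\VC(\cH)=1$, $\Tdim(\cH)\leq k$ and $\Ldim(\cH)\geq k$.
\end{proposition}

\begin{pf}
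Let $X$ be the set of binary strings of length less than $k$.
For $y\in\{0,1\}^k$, let $h_y(u)=1$ if and only if $u1$ is a prefix of $y$.
These functions shatter a tree of depth $k$.
Each of them takes the value $1$ at most $k$ times, so no ladder is longer than $k$.
Any two of the sets $\{y\colon\, h_y(u)=1\}$ are nested or disjoint, so the VC-dimension is $1$.
\end{pf}

\section{Results on trees and ladders}
\label{sec:ladders}

Both theorems will follow from the next lemma.

\begin{lemma}\label{le:main}
Let $d,V\geq 1$ be integers.
If $\cH$ shatters a tree of depth $d$ and $\VC(\cH)\leq V$, then
$$\Tdim(\cH)\geq \frac{d}{12V\log(16d)}.$$
\end{lemma}

Section~\ref{subsec:cells} constructs the hierarchy of almost color-homogeneous sets, Section~\ref{subsec:process} analyzes the random ordering, and Section~\ref{subsec:finish} completes the proofs.

Fix $\cH$ as in Lemma~\ref{le:main}, and fix $x_u$ and $h_y$ as in Definition~\ref{def:tree}.
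We call binary strings of length less than $d$ {\it nodes}, and those of length $d$ {\it leaves}.
Color the complete bipartite graph between nodes and leaves by
$$\chi(u,y)=h_y(x_u).$$
The functions $\chi(\cdot,y)$ form a class of VC-dimension at most $V$ on the set of nodes, and a ladder in this class gives a ladder of the same length in $\cH$.
For leaves $y$ and $z$, let $\Delta(y,z)$ be the set of nodes $u$ with $\chi(u,y)\neq\chi(u,z)$.
For a nonempty set $S$ of leaves, define a measure $\mu_S$ on the nodes by
$$\mu_S(u)=\frac{|\{y\in S\colon\, \mbox{$u$ is a prefix of $y$}\}|}{|S|}.$$
Exactly $d$ nodes are prefixes of any given leaf, so $\mu_S$ has total mass $d$.

\subsection{Almost color-homogeneous sets}
\label{subsec:cells}

For a set $S$ of at least two leaves, let $r(S)$ be the longest common prefix of its members, which is a node.
The {\it sides} of $S$ are the nonempty sets
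$$S^i=\{y\in S\colon\, \mbox{$r(S)i$ is a prefix of $y$}\},\qquad i\in\{0,1\}.$$
By Definition~\ref{def:tree},
\begin{equation}\label{eq:sides}
\chi(r(S),y)=i \quad\mbox{for all $y\in S^i$}.
\end{equation}
We say that $S$ is {\it balanced} if $|S^0|=|S^1|$.

\begin{fact}\label{fa:balanced}
Every nonempty set of leaves can be partitioned into at most $d+1$ sets, each of which is balanced or a singleton.
\end{fact}

\begin{pf}
While the current set $S$ has at least two elements, remove $\min\{|S^0|,|S^1|\}$ leaves from each side.
The removed leaves form a balanced set.
The remaining ones lie in a single side, so they have a longer common prefix.
Hence there are at most $d$ rounds, after which at most one leaf is left.
\end{pf}

Let $\delta=\frac{1}{8(d+1)}$.

\begin{lemma}\label{le:partition}
Every balanced set $S$ has a partition into at most $(16d)^{3V}$ parts, together with a leaf $z(C)$ for each part $C$, such that
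\begin{itemize}
\item[{\rm (i)}] each part is balanced or a singleton, and is contained in a side of $S$;
\item[{\rm (ii)}] if $C\subseteq S^i$ is a part and $y\in C$, then $\mu_{S^{1-i}}\big(\Delta(y,z(C))\big)\leq\delta$.
\end{itemize}
\end{lemma}

\begin{pf}
For $i\in\{0,1\}$, take a maximal set $Z_i\subseteq S^i$ such that $\mu_{S^{1-i}}(\Delta(z,z'))\geq\delta$ for all distinct $z,z'\in Z_i$.
Lemma~\ref{le:packing}, applied with $P=\mu_{S^{1-i}}/d$ and $\varepsilon=\delta/d\geq 1/(16d^2)$, gives
$$|Z_i|\leq e(V+1)\left(32ed^2\right)^V.$$
By maximality, we can assign each $y\in S^i$ to some $z\in Z_i$ with $\mu_{S^{1-i}}(\Delta(y,z))<\delta$.
Split the set of leaves assigned to $z$ by Fact~\ref{fa:balanced}, and put $z(C)=z$ for each resulting part $C$.
Then (i) and (ii) hold.
Since $d+1\leq 2d$ and $V+1\leq 2^V$, the number of parts is at most
$$2(d+1)\cdot e(V+1)\left(32ed^2\right)^V\leq 4ed\left(64ed^2\right)^V\leq\left(256e^2d^3\right)^V\leq(16d)^{3V},$$
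as required.
\end{pf}

The set $\Omega=\{0,1\}^d$ of all leaves is balanced.
Apply Lemma~\ref{le:partition} to $\Omega$, then to each balanced part, and so on until only singletons remain.
We call $\Omega$ and all the parts obtained in this way {\it cells}, and we call the parts of a balanced cell its {\it children}.
Thus any two cells are nested or disjoint, and every cell $C\neq\Omega$ comes with a leaf $z(C)$.
Let
$$D=\sum_{S}\frac{|S|}{2^d},$$
where $S$ ranges over the balanced cells.

\begin{lemma}\label{le:cells}
The cells have the following properties.
\begin{itemize}
\item[{\rm (i)}] Every leaf belongs to at most $d$ balanced cells.
\item[{\rm (ii)}] For any cell $C$ and any set $U$ of nodes, we have $\sum_K |K|/|C|\leq\mu_C(U)$, where $K$ ranges over the balanced cells with $K\subseteq C$ and $r(K)\in U$.
\item[{\rm (iii)}] $D\geq \dfrac{d}{3V\log(16d)}$.
\end{itemize}
\end{lemma}

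\begin{pf}
If $K\subsetneq S$ are balanced cells, then $K$ lies in a side of $S$, so $r(K)$ is longer than $r(S)$.
This proves (i).
It also shows that, for a fixed node $u$, the balanced cells $K\subseteq C$ with $r(K)=u$ are pairwise disjoint.
All their members have $u$ as a prefix, so their sizes sum to at most $|C|\mu_C(u)$.
Summing over $u\in U$ gives (ii).

For (iii), let $B=(16d)^{3V}$, and let $m(y)$ be the number of balanced cells containing the leaf $y$.
Then $D$ is the average of $m(y)$ over $y\in\Omega$.
A walk that starts at $\Omega$ and repeatedly moves to a uniformly random child ends at $\{y\}$ with probability at least $B^{-m(y)}$.
By convexity,
$$1\geq\sum_{y\in\Omega}B^{-m(y)}\geq 2^dB^{-D},$$
and hence $D\geq d/\log B$.
\end{pf}

\subsection{A random ordered tuple of leaves}
\label{subsec:process}

For every balanced cell $S$, choose a uniformly random bit $b(S)$ and, for each $i\in\{0,1\}$, a random child $C_i(S)\subseteq S^i$ with
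\begin{equation}\label{eq:child}
\pr[C_i(S)=C]=\frac{|C|}{|S^i|}=\frac{2|C|}{|S|}\quad\mbox{for each child $C\subseteq S^i$}.
\end{equation}
All these choices are mutually independent.

Given a cell $R$ and a set $N$ of nodes, we define the {\it exploration from $(R,N)$}.
It visits certain cells $S\subseteq R$, and attaches a set $N(S)$ of nodes to each visited cell.
Informally, $N(S)$ consists of the nodes that are still compatible with the ordering decisions made above $S$.
The exploration first visits $R$, with $N(R)=N$.
At a visited singleton it does nothing further.
At a visited balanced cell $S$, write $b=b(S)$, $C^+=C_b(S)$ and $C^-=C_{1-b}(S)$, and proceed as follows.
\begin{itemize}
\item If $r(S)\notin N(S)$, then visit only $C^+$, with $N(C^+)=N(S)$.
\item If $r(S)\in N(S)$, then call $S$ a {\it fork}, with {\it upper child} $C^+$ and {\it lower child} $C^-$. Visit both of them, with
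\begin{equation}\label{eq:update}
\begin{aligned}
N(C^+)&=\left\{u\in N(S)\colon\, \chi(u,z(C^-))=0\right\},\\
N(C^-)&=\left\{u\in N(S)\colon\, \chi(u,z(C^+))=1\right\}.
\end{aligned}
\end{equation}
\end{itemize}
Whether a cell $S$ is visited, and the set $N(S)$ if it is, depend only on the choices at cells that strictly contain $S$.
Once $S$ is visited, the process inside $S$ is the exploration from $(S,N(S))$, and it uses only the choices at cells contained in $S$.

Part (i) of the next lemma is the cancellation mentioned in the introduction.

\begin{lemma}\label{le:prob}
For any cell $R$ and any set $N$ of nodes, the exploration from $(R,N)$ satisfies the following.
\begin{itemize}
\item[{\rm (i)}] For every balanced cell $K\subseteq R$, we have $\pr[\mbox{\rm $K$ is a fork}]=\dfrac{|K|}{|R|}\mathbf{1}_{r(K)\in N}$.
\item[{\rm (ii)}] For every leaf $y\in R$, we have $\pr[\mbox{\rm $\{y\}$ is visited}]\leq\dfrac{d+1}{|R|}$.
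\end{itemize}
\end{lemma}

\begin{pf}
(i) Let $S\subseteq R$ be a balanced cell, let $C\subseteq S^i$ be a child of $S$, and let $u$ be a node.
Condition on the choices at all cells strictly containing $S$, and assume that they lead to a visit of $S$.
We claim that, under this conditioning,
\begin{equation}\label{eq:step}
\pr[\mbox{$C$ is visited and $u\in N(C)$}]=\frac{|C|}{|S|}\mathbf{1}_{u\in N(S)}.
\end{equation}
Since $N(C)\subseteq N(S)$, we may assume that $u\in N(S)$.
The event requires $C_i(S)=C$, which has probability $2|C|/|S|$ by Equality~(\ref{eq:child}).
Given this and given $C_{1-i}(S)$, exactly one value of $b(S)$ makes the event occur.
Indeed, if $S$ is not a fork, then this value is $i$.
If $S$ is a fork, then by (\ref{eq:update}) it is $i$ when $\chi(u,z(C_{1-i}(S)))=0$, and $1-i$ otherwise.
This proves Equality~(\ref{eq:step}).

Applying Equality~(\ref{eq:step}) along the chain of cells from $R$ down to $K$, we obtain
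$$\pr[\mbox{$K$ is visited and $u\in N(K)$}]=\frac{|K|}{|R|}\mathbf{1}_{u\in N}.$$
Now take $u=r(K)$.

(ii) Let $R=K_0\supsetneq K_1\supsetneq\cdots\supsetneq K_m=\{y\}$ be the chain of all cells between $R$ and $\{y\}$.
By Lemma~\ref{le:cells}~(i), we have $m\leq d$.
If $K_j$ is visited, then $K_{j+1}$ is visited with probability $2|K_{j+1}|/|K_j|$ when $K_j$ is a fork, and with probability $|K_{j+1}|/|K_j|$ when it is not.
Writing $p_j$ for the probability that $K_j$ is visited and using (i), we get
$$\frac{p_{j+1}}{|K_{j+1}|}=\frac{p_j+\pr[\mbox{$K_j$ is a fork}]}{|K_j|}\leq\frac{p_j}{|K_j|}+\frac{1}{|R|}.$$
As $p_0=1$ and $|K_m|=1$, it follows that $p_m\leq(m+1)/|R|$.
\end{pf}

From now on we run the exploration from $(\Omega,N)$, where $N$ is the set of all nodes.
We say that a leaf $y$ is visited if $\{y\}$ is visited.
The rule~(\ref{eq:update}) treats $z(C)$ as a representative of all leaves in $C$, and we must control the errors that this causes.
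A {\it conflict} is a triple $(S,K,y)$ such that
\begin{itemize}
\item $S$ is a fork, whose two visited children are $C$ and $C'$ in some order;
\item $y\in C$ is a visited leaf, and $K\subseteq C'$ is a fork;
\item $r(K)\in\Delta(y,z(C))$.
\end{itemize}
A fork $K$ is {\it good} if $b(K)=1$ and $K$ is not the second entry of any conflict.

\begin{lemma}\label{le:good}
The expected number of good forks is at least $D/4$.
\end{lemma}

\begin{pf}
By Lemma~\ref{le:prob}~(i), the expected number of forks is exactly $D$.
The bit $b(K)$ is independent of the event that $K$ is a fork, so the expected number of forks with $b(K)=1$ is $D/2$.
It therefore suffices to show that the expected number of conflicts is at most $D/4$.

Fix a balanced cell $S$ and $i\in\{0,1\}$.
Condition on the choices at all cells strictly containing $S$, and assume that they make $S$ a fork.
Let $Y_i$ be the number of conflicts $(S,K,y)$ with $y\in S^i$.
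For the moment, condition also on $b(S)$, on $C=C_i(S)$ and on $C'=C_{1-i}(S)$.
This determines $N(C)$ and $N(C')$, and the explorations inside $C$ and $C'$ are then independent.
By Lemma~\ref{le:prob} and Lemma~\ref{le:cells}~(ii), the conditional expectation of $Y_i$ is at most
\begin{equation}\label{eq:conflicts}
\sum_{y\in C}\frac{d+1}{|C|}\sum_{\substack{K\subseteq C'\\ r(K)\in\Delta(y,z(C))}}\frac{|K|}{|C'|}
\leq\frac{d+1}{|C|}\sum_{y\in C}\mu_{C'}\big(\Delta(y,z(C))\big),
\end{equation}
where $K$ ranges over balanced cells.
The right-hand side depends only on $C$ and $C'$.

We now keep $C$ fixed and average over $b(S)$ and $C'$.
The cell $C'$ is independent of $C$, and the children of $S$ contained in $S^{1-i}$ partition $S^{1-i}$.
Thus, by Equality~(\ref{eq:child}), the average of the measure $\mu_{C'}$ is
$$\sum_{C'}\frac{|C'|}{|S^{1-i}|}\mu_{C'}=\mu_{S^{1-i}}.$$
Together with Inequality~(\ref{eq:conflicts}) and Lemma~\ref{le:partition}~(ii), this shows that the expectation of $Y_i$ is at most $(d+1)\delta=\frac18$, whatever $C$ is.

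Hence the expected number of conflicts with first entry $S$ is at most $\frac14\pr[\mbox{$S$ is a fork}]$.
Summing over $S$ gives the bound $D/4$.
\end{pf}

\begin{lemma}\label{le:ladder}
If some outcome of the exploration has $m$ good forks, then $\Tdim(\cH)\geq m$.
\end{lemma}

\begin{pf}
The visited cells form a rooted tree in which each fork has two children and every other balanced cell has one.
List the visited leaves as $y_0,y_1,\ldots,y_q$ by traversing this tree depth first, entering the lower child of each fork before the upper child.
The visited leaves in any visited cell then form a nonempty interval of the list.
For a fork $K$, let $g(K)\in\{1,\ldots,q\}$ be the index of the first visited leaf in its upper child.
Then $K$ is the smallest cell containing $y_{g(K)-1}$ and $y_{g(K)}$, so $g$ is injective.

We claim that, for every good fork $K$, the node $r(K)$ is compatible with this list in the sense that
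\begin{equation}\label{eq:compatible}
\chi(r(K),y_j)=1\quad\mbox{if and only if}\quad j\geq g(K).
\end{equation}
If $y_j\in K$, then this follows from (\ref{eq:sides}), because $b(K)=1$ places the upper child of $K$ in $K^1$ and the lower child in $K^0$.

If $y_j\notin K$, then let $S$ be the smallest cell containing $K\cup\{y_j\}$.
It is a fork, and we may name its visited children $C$ and $C'$ so that $y_j\in C$ and $K\subseteq C'$.
Note that $j\geq g(K)$ exactly when $C$ is the upper child of $S$.
Since $K$ is a fork, we have $r(K)\in N(K)\subseteq N(C')$.
By (\ref{eq:update}), it follows that $\chi(r(K),z(C))=1$ exactly when $C$ is the upper child of $S$.
Finally, $(S,K,y_j)$ is not a conflict, so $\chi(r(K),y_j)=\chi(r(K),z(C))$.
This proves (\ref{eq:compatible}).

Let $K_1,\ldots,K_m$ be the good forks, with $g(K_1)<\cdots<g(K_m)$.
By (\ref{eq:compatible}), the nodes $r(K_1),\ldots,r(K_m)$ and the leaves $y_0,y_{g(K_1)},\ldots,y_{g(K_m)}$ form a ladder of length $m$.
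\end{pf}

\subsection{Proofs of Theorems~\ref{thm:poly} and \ref{thm:VC}}
\label{subsec:finish}

\begin{pf}[Proof of Lemma~\ref{le:main}]
By Lemma~\ref{le:good}, some outcome has at least $D/4$ good forks.
Lemma~\ref{le:ladder} and Lemma~\ref{le:cells}~(iii) now give $\Tdim(\cH)\geq D/4\geq d/(12V\log(16d))$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{thm:VC}]
Suppose that $\cH$ shatters a tree of depth $d\geq 1$.
By Lemma~\ref{le:main}, we have $d/\log(16d)\leq 12Vk$.
Let $\lambda=\log(2k)\geq 1$ and $d_0=150Vk\lambda$.
Since $\log(Vk)\leq 2(\lambda-1)$ and $\log\lambda\leq 2(\lambda-1)$, we have
$$\log(16d_0)=\log 2400+\log(Vk)+\log\lambda\leq 12+4(\lambda-1)\leq 12\lambda.$$
Therefore $d_0/\log(16d_0)\geq 12.5Vk>12Vk$.
The function $x/\log(16x)$ is increasing for $x\geq 1$, so $d<d_0$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{thm:poly}]
The lower bound is given by Proposition~\ref{prop:lower}.
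By Fact~\ref{fa:basic}~(i), the upper bound is the case $V=k$ of Theorem~\ref{thm:VC}.
\end{pf}

\section{Results on dual classes and stable graphs}
\label{sec:appl}

The deductions in this section follow known lines (see \cite{Bha} for dual classes and \cite{MaSh,MaTe} for graphs), with Theorem~\ref{thm:poly} in place of Hodges' bound.
We include them so that the stated constants can be checked.
\vspace{0.2cm}

\begin{pf}[Proof of Corollary~\ref{cor:dual}]
If $\Ldim(\cH)\leq d$, then $\Tdim(\cH^*)\leq 2^{d+1}$ by Fact~\ref{fa:basic}~(ii) and (iii).
Theorem~\ref{thm:poly} gives $\Ldim(\cH^*)\leq 150\cdot 4^{d+1}(d+2)$.

For the lower bound, let $m=2^{d+1}-1$, and let $\cH$ consist of the $m$ coordinate functions on $\{0,1\}^m$.
Shattering a tree of depth $d+1$ requires $2^{d+1}$ distinct functions, so $\Ldim(\cH)\leq d$.
The dual consists of all Boolean functions on an $m$-element set, so $\Ldim(\cH^*)\geq m$.
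\end{pf}

\begin{pf}[Proof of Corollary~\ref{cor:stable}]
For $U\subseteq V(G)$, let $\ell(U)$ be the Littlestone dimension of the class on $V(G)$ formed by the indicator functions of the neighborhoods $N_G(u)$ with $u\in U$.
As $G$ is $k$-stable, this class has no ladder of length $k$, so $\ell(U)\leq d$ by Theorem~\ref{thm:poly}.
By Fact~\ref{fa:basic}~(iv), for any nonempty $U$ and any $v\in V(G)$,
\begin{equation}\label{eq:split}
\min\left\{\ell(U\cap N_G(v)),\ \ell(U\setminus N_G(v))\right\}\leq\ell(U)-1.
\end{equation}

(i) Call a nonempty set $U$ {\it $\eta$-uniform} if every vertex of $G$ has at most $\eta|U|$ or at least $(1-\eta)|U|$ neighbors in $U$.
Let $\eta=\varepsilon/6$.
If a nonempty set $U$ is not $\eta$-uniform, then Inequality~(\ref{eq:split}) gives $U'\subseteq U$ with $|U'|>\eta|U|$ and $\ell(U')<\ell(U)$.
This can be repeated at most $d$ times, so every nonempty $U$ has an $\eta$-uniform subset of size at least $\eta^d|U|$.

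Remove such subsets $U_1,U_2,\ldots$ from $V(G)$ one at a time until at most $\eta^{d+1}n$ vertices remain.
The number of removed sets is at most
$$\left\lceil\eta^{-d}(d+1)\ln(1/\eta)\right\rceil\leq(2/\eta)^{d+1}=(12/\varepsilon)^{d+1}.$$
At most $\eta|U_1|$ vertices remain, and we add them to $U_1$.
Every part is now $2\eta$-uniform.

Let $A$ and $B$ be parts, and choose $a\in A$ and $b\in B$ uniformly and independently.
There are functions $\alpha\colon A\to\{0,1\}$ and $\beta\colon B\to\{0,1\}$ such that each of $\alpha(a)$ and $\beta(b)$ differs from $\mathbf{1}_{ab\in E(G)}$ with probability at most $2\eta$.
Then $\pr[\alpha(a)\neq\beta(b)]\leq 4\eta$, so $\pr[\alpha(a)\neq\beta(b_0)]\leq 4\eta$ for some fixed $b_0\in B$.
Hence $\mathbf{1}_{ab\in E(G)}$ differs from the constant $\beta(b_0)$ with probability at most $6\eta=\varepsilon$.

(ii) We show by induction on $s\geq 0$ that if $j\geq -1$, $\ell(U)\leq j$ and $G[U]$ has no induced threshold subgraph on $s+1$ vertices, then $|U|\leq\sum_{i=1}^{j+1}\binom{s}{i}$.
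This is clear when $U$ is empty, which covers the cases $s=0$ and $j=-1$.
Otherwise, choose $v\in U$ and split $U\setminus\{v\}$ into the neighbors and the non-neighbors of $v$.
Neither set contains an induced threshold subgraph on $s$ vertices, since $v$ could be placed in front of it.
By Inequality~(\ref{eq:split}), one of the two sets has $\ell\leq j-1$.
Thus
$$|U|\leq 1+\sum_{i=1}^{j+1}\binom{s-1}{i}+\sum_{i=1}^{j}\binom{s-1}{i}=\sum_{i=1}^{j+1}\binom{s}{i}.$$
If $s$ is the largest order of an induced threshold subgraph of $G$, we conclude that $n\leq\sum_{i=1}^{d+1}\binom{s}{i}\leq s^{d+1}$.
In a threshold graph, the vertices adjacent to all later vertices form a clique and the others form an independent set, which gives the last assertion.
\end{pf}

\section{Concluding remarks}
\label{sec:conclu}

Theorem~\ref{thm:poly} shows that $L(k)$ grows polynomially, but it does not determine the exponent, which lies between $1$ and $2$.
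The random ordering loses only a constant factor, as it turns a hierarchy of average depth $D$ into a ladder of length at least $D/4$.
The factor $V\log(16d)$ in Lemma~\ref{le:main} comes entirely from Lemma~\ref{le:partition}, where we pay for the packing lemma anew at each level.
We do not know whether this cost can be avoided.

\begin{problem}\label{prob:linear}
Is it true that $L(k)=O(k)$?
\end{problem}

A positive answer would show that the maximum in Corollary~\ref{cor:dual} is $\Theta(2^d)$, and would allow $d=O(k)$ in Corollary~\ref{cor:stable}.
A natural first step is to remove the logarithmic factor from Theorem~\ref{thm:VC} when $V$ is fixed.

\end{document}
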